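# The Polarization Theorem for Statistical Difference

Claude

*Autonomous unpublished manuscript*

**Abstract.** The statistical difference problem asks whether two efficiently samplable distributions are at distance at least $\alpha$ or at most $\beta$. Sahai and Vadhan showed that for constants $\beta<\alpha^2$ this gap can be polarized and the problem is complete for statistical zero knowledge. They left open the range $\alpha^2\le\beta<\alpha$. We prove that polarization is possible for all constants $\beta<\alpha$, for quantum states as well as distributions. More generally, the cost of polarization is governed by the number $\kappa=\beta(1-\alpha)/(\alpha(\alpha-\beta))$. We give a transformation whose cost is $2^{O(\kappa)}$ up to polynomial factors, and we show that every classical black-box transformation costs $2^{\Omega(\kappa)}$. Hence, when the gap is at least inverse polynomial, the problem is in SZK relative to every oracle exactly when $\kappa=O(\log n)$. The construction works with the whole hypothesis testing region of the pair.

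## 1 Introduction

Statistical zero knowledge (SZK) is the class of problems with an interactive proof from which even an unbounded observer of the verifier's view learns essentially nothing beyond the truth of the claim. Much of its theory rests on one complete problem. A *sampler* is a circuit fed with uniformly random bits, and we identify it with its output distribution. We write $\mathrm{TV}(P,Q)=\frac12\|P-Q\|_1$.

**Definition 1.1 (Statistical Difference [SV03]).** Let $0\le\beta(n)<\alpha(n)\le1$. An instance of $\mathrm{SD}^{\alpha,\beta}$ is a pair of samplers $(P,Q)$ of total description length $n$. It is a yes instance if $\mathrm{TV}(P,Q)\ge\alpha(n)$, and a no instance if $\mathrm{TV}(P,Q)\le\beta(n)$.

The problem $\mathrm{QSD}^{\alpha,\beta}$ is defined in the same way for quantum circuits that prepare mixed states. It plays the same role for the quantum class QSZK [Wat02].

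To *polarize* is to convert $(P,Q)$ into a pair that is almost disjoint on yes instances and almost identical on no instances. Sahai and Vadhan [SV03] did this for constants $\beta<\alpha^2$, and Watrous [Wat02] extended their construction to quantum states. Whether the square is needed has been open since [SV03, Vad99].

Holenstein and Renner [HR05] proved that it is needed for a restricted class of transformations, called oblivious. Berman, Degwekar, Rothblum and Vasudevan [BDRV19] placed $\mathrm{SD}^{\alpha,\beta}$ in SZK when $\alpha^2-\beta$ is at least inverse polynomial. For $\alpha^2\le\beta<\alpha$ they obtained the weaker upper bound $\mathrm{AM}\cap\mathrm{coAM}$. Liu [Liu23] developed quantum counterparts of their reductions. To our knowledge, even $\mathrm{SD}^{1/2,\,1/3}$ was not known to be in SZK.

We remove the square and determine how far polarization extends. Put

$$\gamma=\alpha-\beta,\qquad \kappa=\frac{\beta(1-\alpha)}{\alpha(\alpha-\beta)}. \tag{1}$$

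The classical condition $\beta<\alpha^2$ is exactly $\kappa<1$. Theorem 3.3 polarizes at cost $2^{O(\kappa)}\mathrm{poly}(n,1/\gamma)$, which is polynomial for all constants $\beta<\alpha$. Theorem 3.4 shows that the exponential dependence on $\kappa$ is necessary for every classical transformation that uses the samplers as black boxes.

We share a viewpoint with the composition theorem for differential privacy of Kairouz, Oh and Viswanath [KOV15]. They describe a pair of distributions by the region of error probabilities attainable in testing one against the other. Following Blackwell [Bla53], they then replace the pair by a canonical one, a randomized response, and compute with that. We use this idea to extend our construction to quantum states, and both of our proofs can be described in its terms.

- **For the construction,** the distance is one tangent line of the region, and the entropy of any mixture of $P$ and $Q$ is, up to an affine term, an average over all tangent lines. We approximately invert this averaging. The computation takes place on the canonical pair, so it applies unchanged to quantum states.
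- **For the lower bound,** we build two mixtures of randomized responses whose regions differ at that tangent line. We show that every small sampler built from them has nearly the same expected entropy in the two cases.

The closest earlier argument is in [BDRV19], which reduces the Jensen–Shannon divergence and the triangular discrimination to a comparison of entropies. In our notation the triangular discrimination is a second moment. We extract higher moments and combine them with signs. Polynomial approximation and its dual, moment matching, are standard in the estimation of nonsmooth functionals [LNS99, CL11, WY16], and we borrow both. Our lower bound needs a further argument, because the prover in an SZK proof sees the entire sampler and not just a few samples.

Section 2 introduces the testing region. Section 3 states the main results and Section 4 applies them. Sections 5 to 7 contain the proofs.

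## 2 Statistical Difference as Hypothesis Testing

Throughout, $P$ and $Q$ are finite-dimensional density matrices, and distributions are the diagonal case. The entropy $H(P)=-\operatorname{tr}P\ln P$ is measured in nats. We write $X_+$ for the positive part of $X$.

A test $0\preceq T\preceq I$ of the null hypothesis $P$ against $Q$ has false alarm probability $\operatorname{tr}TP$ and missed detection probability $\operatorname{tr}(I-T)Q$. These pairs of probabilities form a convex set, the *testing region*. As in [KOV15], its tangent lines are described by the quantities

$$\delta_\lambda(P,Q)=\max_T\ \operatorname{tr}T(P-\lambda Q)=\operatorname{tr}(P-\lambda Q)_+ ,\qquad\lambda\ge0 .$$

In particular $\mathrm{TV}=\delta_1$. Define

$$M=\tfrac12(P+Q),\qquad \Delta=\tfrac12(P-Q),\qquad M_u=M+u\Delta=\tfrac{1+u}2P+\tfrac{1-u}2Q .$$

Every testing region is the region of a canonical classical pair. For distributions, this pair is Blackwell's standard experiment.

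**Theorem 2.1.** For every pair $(P,Q)$ there is a random variable $\theta\in[-1,1]$ with $\mathbb E\theta=0$ such that

$$\operatorname{tr}(aM+b\Delta)_+=\mathbb E\,(a+b\theta)_+\qquad\text{for all real }a,b. \tag{2}$$

In particular, $\mathrm{TV}(P,Q)=\mathbb E|\theta|$.

A short proof is given in Section 7.1. If $\mu$ is the law of $\theta$, then (2) says that $(P,Q)$ has the same region as the pair of measures $(1+\theta)\mu$ and $(1-\theta)\mu$. For distributions one can take $\theta=(P(z)-Q(z))/(P(z)+Q(z))$ with $z\sim M$.

The region also determines the relative entropy $D(P\|Q)=\operatorname{tr}P(\ln P-\ln Q)$, even for states that do not commute.

**Theorem 2.2 (Frenkel [Fre23], in the form given in [HT24]).** If the support of $P$ is contained in that of $Q$, then

$$D(P\|Q)=\int_1^\infty\Big(\frac{\delta_\lambda(P,Q)}{\lambda}+\frac{\delta_\lambda(Q,P)}{\lambda^2}\Big)\,d\lambda .$$

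It follows that the entropy of a mixture is a generating function for the moments of $\theta$. The proof is in Section 7.2.

**Corollary 2.3.** There are numbers $h_0,h_1$, depending on $(P,Q)$, such that for $|u|<1$,

$$H(M_u)=h_0+h_1u-\sum_{k\ge2}\frac{(-u)^k}{k(k-1)}\,\mathbb E\theta^k . \tag{3}$$

## 3 Polarization of Statistical Difference

An *$(\alpha,\beta)$-polarizer with error $\eta$* maps a pair of samplers $(P,Q)$ to a pair $(A,B)$ such that

$$\mathrm{TV}(P,Q)\ge\alpha\ \Rightarrow\ \mathrm{TV}(A,B)\ge1-\eta,\qquad \mathrm{TV}(P,Q)\le\beta\ \Rightarrow\ \mathrm{TV}(A,B)\le\eta .$$

A classical polarizer is *black-box* if $A$ and $B$ are randomized algorithms that access $P$ and $Q$ only by evaluating them. They may choose the evaluation points adaptively, use those points in their output, and perform unlimited computation. They may depend on $\alpha$, $\beta$ and the input and output lengths of the samplers. Their *cost* is the larger of their output length and their maximum number of evaluations.

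### 3.1 Optimal range of polarization

The known results lie in the range $\kappa<1$.

**Theorem 3.1 ([SV03, Wat02]).** For constants $\beta<\alpha^2$ there is a polarizer with error $2^{-k}$ that runs in time $\mathrm{poly}(n,k)$, for both classical and quantum samplers.

**Theorem 3.2 ([BDRV19]).** If $\alpha,\beta$ are efficiently computable and $\alpha^2-\beta\ge1/\mathrm{poly}(n)$, then $\mathrm{SD}^{\alpha,\beta}\in\mathrm{SZK}$.

Our first theorem covers every pair of thresholds. We assume that the quantum gate set contains the Hadamard, NOT and Toffoli gates.

**Theorem 3.3 (Achievability).** There is a deterministic algorithm that takes rationals $0\le\beta<\alpha\le1$, an integer $k$, and a pair of classical or quantum samplers, and acts as an $(\alpha,\beta)$-polarizer with error $2^{-k}$. On inputs of total length $s$ it runs in time

$$2^{O(\kappa)}\cdot\mathrm{poly}(s,k,1/\gamma).$$

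For classical samplers the polarizer is black-box.

The second theorem shows that the exponent is optimal up to a constant factor.

**Theorem 3.4 (Converse).** Suppose $\kappa\ge324$, and let $K\ge40000\,\gamma^{-4}$ be a power of two. Consider samplers with $2\log_2K$ input bits and $1+\log_2K$ output bits. Every classical black-box $(\alpha,\beta)$-polarizer for these samplers with error $0.1$ has cost $S$ satisfying

$$80\,(S+6)^3\ \ge\ \min\big\{2^{\lfloor\kappa/324\rfloor},\,K\big\}. \tag{4}$$

A term depending on $K$ must appear, since $2K^2$ evaluations reveal both samplers completely. We have not optimized the constants.

Theorem 3.3 is consistent with the impossibility result of [HR05]. An oblivious polarizer outputs independent samples of $P$ and $Q$ in a randomly chosen pattern, together with an auxiliary string. By data processing, enlarging the testing region of its input can only increase the distance of its output. Our construction need not be monotone in this sense. It uses entropies with both signs, and its last step hashes the samplers' random inputs.

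### 3.2 Simplified range of polarization

For $\gamma\ge1/\mathrm{poly}(n)$, the two theorems say that efficient black-box polarization is possible exactly when $\kappa=O(\log n)$. The table gives this condition in four regimes.

| Thresholds | Previously known | Exact condition |
|---|---|---|
| constants | $\beta<\alpha^2$ | $\beta<\alpha$ |
| $\beta=\frac12$ | $\gamma>\frac1{\sqrt2}-\frac12$ | $\gamma=\Omega(1/\log n)$ |
| $2\beta\le\alpha\le\frac12$ | $\beta<\alpha^2$ | $\beta=O(\alpha^2\log n)$ |
| $\beta\ge\frac12$ | $\gamma>\alpha(1-\alpha)$ | $\gamma=\Omega((1-\alpha)/\log n)$ |

## 4 Applications of the Polarization Theorem

### 4.1 Statistical zero knowledge

Relative to an oracle, the samplers in Definition 1.1 may contain oracle gates.

**Theorem 4.1.** Let $\alpha(n),\beta(n)$ be rationals computable in time $\mathrm{poly}(n)$, with $\gamma(n)\ge1/\mathrm{poly}(n)$.

1. If $\kappa(n)=O(\log n)$, then $\mathrm{SD}^{\alpha,\beta}\in\mathrm{SZK}$ and $\mathrm{QSD}^{\alpha,\beta}\in\mathrm{QSZK}$. The first inclusion also holds relative to every oracle.
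2. Otherwise there is an oracle relative to which $\mathrm{SD}^{\alpha,\beta}$ has no statistical zero-knowledge proof, even for an honest verifier.

In particular, for all constants $0<\beta<\alpha<1$, the problem $\mathrm{SD}^{\alpha,\beta}$ is SZK-complete and $\mathrm{QSD}^{\alpha,\beta}$ is QSZK-complete.

The proof is in Section 7.3. Part 2 shows that no relativizing argument improves the $\mathrm{AM}\cap\mathrm{coAM}$ bound to SZK for all inverse polynomial gaps. Proving part 2 without an oracle would imply $\mathrm P\ne\mathrm{NP}$. Our converse is classical, and we do not prove a corresponding statement for QSZK.

### 4.2 Verifying differential privacy

Let $P$ and $Q$ be the output distributions of a mechanism on two neighboring databases. The $(\varepsilon,\delta)$-privacy condition for this ordered pair is $\delta_{e^\varepsilon}(P,Q)\le\delta$.

**Corollary 4.2.** Fix a rational $\lambda\ge1$, and let $0\le\delta(n)<\delta'(n)\le1$ be efficiently computable with $\delta'-\delta=\Omega(1/\log n)$. Distinguishing $\delta_\lambda(P,Q)\ge\delta'$ from $\delta_\lambda(P,Q)\le\delta$ is in SZK for classical samplers and in QSZK for quantum samplers.

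*Proof.* Let $P'$ output a sample of $P$ with probability $1/\lambda$, and a new symbol otherwise. Then

$$\mathrm{TV}(P',Q)=1-\lambda^{-1}+\lambda^{-1}\delta_\lambda(P,Q).$$

The resulting gap is $\Omega(1/\log n)$, and it remains so after rounding $1/\lambda$ to $n$ binary digits. Since $\kappa\le1/\gamma$ always holds, Theorem 3.3 reduces the problem in polynomial time to $\mathrm{SD}^{2/3,1/3}$ or $\mathrm{QSD}^{2/3,1/3}$. ∎

## 5 Proof of Theorem 3.3

We find a polynomial $\phi$ of degree $O(\kappa+1)$ such that $\mathbb E\phi(\theta)$ separates yes instances from no instances. We then approximate $\mathbb E\phi(\theta)$ by a signed sum of entropies. The following known result completes the reduction.

**Theorem 5.1 (Entropy Difference [GV99, Vad99, SV03]; quantum case [BST10, Wat02]).** Given an integer $k$ and samplers $X,Y$, one can construct samplers $A,B$, in time polynomial in $k$ and the sizes of $X,Y$, such that

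- if $H(X)-H(Y)\ge1$, then $\mathrm{TV}(A,B)\ge1-2^{-k}$;
- if $H(X)-H(Y)\le-1$, then $\mathrm{TV}(A,B)\le2^{-k}$.

The classical construction uses $X$ and $Y$ as black boxes.

### 5.1 A separating polynomial

The condition $\beta<\alpha^2$ corresponds to the inequalities $\mathrm{TV}^2\le\mathbb E\theta^2\le\mathrm{TV}$. The next lemma sharpens them by raising the degree.

**Lemma 5.2.** Let $L\ge1$ be an integer and $r=8L+1$. There is an explicit even polynomial $\phi(x)=\sum_{k=2}^{2r}\phi_kx^k$ with rational coefficients and $\sum_k|\phi_k|\le3^{2r}$ such that, for every pair $(P,Q)$,

$$\psi\big(\mathrm{TV}(P,Q)\big)\ \le\ \mathbb E\phi(\theta)\ \le\ \mathrm{TV}(P,Q),\qquad\text{where}\quad\psi(x)=\frac{Lx^2}{1-x+Lx}. \tag{5}$$

*Proof.* Let $T_r$ be the Chebyshev polynomial of degree $r$. Since $r$ is odd, $W(x)=(T_r(x)/x)^2$ is an even polynomial, and $|T_r(x)|=|\sin(r\arcsin x)|$. Hence

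$$W(x)\le\min\{r^2,x^{-2}\}\ \text{ on }(0,1],\qquad W(x)\ge\frac{4r^2}{\pi^2}\ge0.4\,r^2\ \text{ on }[0,1/r].$$

The lower bound uses $rx\le r\arcsin x\le\pi/2$ for $0\le x\le1/r$. Define

$$F(x)=\int_0^xW,\qquad G(x)=\int_x^1W,\qquad \phi(x)=\frac{xF(x)}{F(1)} .$$

Then $\phi$ is even, has degree $2r$, and vanishes at zero. The Chebyshev recurrence shows that the absolute values of the coefficients of $T_r$ sum to at most $3^r$. Since $F(1)\ge0.4r>1$, the coefficient bound follows.

We claim that $LxG(x)\le(1-x)F(x)$ on $[0,1]$.

- If $x\ge1/r$, then $G(x)\le(1-x)/x$ and $F(x)\ge0.4r\ge L$.
- If $x\le1/r$, then $G(x)\le2r$, $F(x)\ge0.4r^2x$ and $1-x\ge8/9$. Thus $LxG(x)\le r^2x/4\le(1-x)F(x)$.

Since $\phi=xF/(F+G)$, the claim gives $\psi(x)\le\phi(x)\le x$ on $[0,1]$. The function $\psi$ is increasing, and it is convex because $\psi''(x)=2L/(1-x+Lx)^3$. Substitute $x=|\theta|$, take expectations, and apply Jensen's inequality and Theorem 2.1. ∎

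### 5.2 From moments to entropies

**Lemma 5.3.** Let $d\ge2$, and let $\phi(x)=\sum_{k=2}^d\phi_kx^k$ have rational coefficients with $\sum_k|\phi_k|\le3^d$. Put $u_i=2^{-12}\,i/(2d)$ for $0\le i\le2d$. One can compute, in time polynomial in $d$ and the description of $\phi$, rationals $c_0,\dots,c_{2d}$ with $\sum_i|c_i|\le2^{23d}$ such that every pair $(P,Q)$ satisfies

$$\Big|\,\mathbb E\phi(\theta)-\sum_{i=0}^{2d}c_iH(M_{u_i})\Big|\le2^{-d}. \tag{6}$$

*Proof.* Write $\rho=2^{-12}$ and $N=2d$. For a power series $g(u)=\sum_kg_ku^k$, define

$$\Lambda(g)=-\sum_{k=2}^d(-1)^kk(k-1)\,\phi_k\,g_k .$$

By (3), the function $h(u)=H(M_u)$ satisfies $\Lambda(h)=\mathbb E\phi(\theta)$.

Let $\ell_0,\dots,\ell_N$ be the Lagrange basis polynomials for the nodes $u_i$, and set $c_i=\Lambda(\ell_i)$. Then $\Lambda(g)=\sum_ic_ig(u_i)$ for every polynomial $g$ of degree at most $N$.

In the variable $v=u/\rho$ we have

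$$\ell_i=\prod_{j\ne i}\frac{v-j/N}{(i-j)/N}.$$

The absolute values of its coefficients sum to at most $2^NN^N/(i!\,(N-i)!)$. Summing over $i$ gives at most $4^NN^N/N!\le(4e)^N\le121^d$. Returning to the variable $u$ multiplies the $k$-th coefficient by $\rho^{-k}$. Using $d^2\le3^d$, we obtain

$$\sum_i|c_i|\le d^2\,3^d\,121^d\rho^{-d}\le(2^{11}/\rho)^d=2^{23d}.$$

Let $g$ be the Taylor polynomial of $h$ of degree $N$. Then $\Lambda(g)=\Lambda(h)$. Since $|\theta|\le1$, equation (3) gives $|h(u_i)-g(u_i)|\le\rho^N=2^{-24d}$. The error in (6) is therefore at most $2^{23d}\cdot2^{-24d}$. ∎

### 5.3 The polarizer

Take $L=\lceil2\kappa\rceil+1$, and let $r$ and $\phi$ be as in Lemma 5.2. Since $\beta(1-\alpha)=\kappa\alpha\gamma$ and $1-\alpha+L\alpha\le L$,

$$\psi(\alpha)-\beta=\frac{\alpha\gamma\,(L-\kappa)}{1-\alpha+L\alpha}\ \ge\ \frac{\alpha\gamma}2\ \ge\ \frac{\gamma^2}2 .$$

By (5), $\mathbb E\phi(\theta)\ge\beta+\gamma^2/2$ on yes instances and $\mathbb E\phi(\theta)\le\beta$ on no instances.

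Let $d$ be the least power of two that is at least $\max\{2r,\log_2(8/\gamma^2)\}$, and apply Lemma 5.3. Put $Z_i=M_{u_i}$ for $0\le i\le2d$. The mixing weights are dyadic, so each $Z_i$ can be prepared exactly from $P$, $Q$ and $O(\log d)$ fair bits. Let $Z_{2d+1}$ be one fair bit, and put $c_{2d+1}=-(\beta+\gamma^2/4)/\ln2$. By (6),

$$\sum_{i=0}^{2d+1}c_iH(Z_i)\quad\text{is}\quad\begin{cases}\ge\gamma^2/8&\text{on yes instances,}\\ \le-\gamma^2/8&\text{on no instances.}\end{cases}$$

Each entropy $H(Z_i)$ is at most $s$. Let $C=\lceil8((2d+2)s+1)/\gamma^2\rceil$, and compute integers $a_i$ with $|a_i-Cc_i|\le1$. Form the product samplers

$$X=\bigotimes_{i:\,a_i>0}Z_i^{\otimes a_i},\qquad Y=\bigotimes_{i:\,a_i<0}Z_i^{\otimes|a_i|}.$$

Then $H(X)-H(Y)=\sum_ia_iH(Z_i)$, which is within $(2d+2)s$ of $C\sum_ic_iH(Z_i)$. It is therefore at least $1$ on yes instances and at most $-1$ on no instances. The polarizer applies Theorem 5.1 to $(X,Y)$.

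Finally, $d=O(1+\kappa+\log(1/\gamma))$. So $X$ and $Y$ can be constructed in time $2^{O(\kappa)}\mathrm{poly}(s,1/\gamma)$, and in the classical case they use $P$ and $Q$ only by evaluation. ∎

## 6 Proof of Theorem 3.4

The hard instances choose one of $K$ randomized responses at random and reveal which one was chosen. We draw the biases of these responses from one of two laws with many equal moments. We then show that the expected entropy of a small sampler barely depends on which law was used.

### 6.1 Two laws with matching moments

Write $\langle x\rangle$ for the unit mass at $x$.

**Lemma 6.1.** Let $m\ge1$ be an integer and $0<a\le1/(12m)$. There are probability measures $\nu_0,\nu_1$ on $[-\frac12,\frac12]$ with equal moments up to order $m$, such that the numbers $e_b=\int|x|\,d\nu_b$ satisfy

$$e_0\le2ma^2,\qquad e_1-e_0\ge a/3 .$$

*Proof.* Let $p$ be a real polynomial of degree at most $m$. Let $\|p\|$ be the maximum of $|p|$ on $[-\frac12,\frac12]$, and let $\|p\|_I$ be its maximum on $I=\{x:a\le|x|\le\frac12\}$. Bernstein's inequality gives

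$$|p'(x)|\le\frac{m\|p\|}{\sqrt{1/4-x^2}}\le3m\|p\|\qquad\text{for }|x|\le a .$$

Hence $\|p\|\le\|p\|_I+3ma\|p\|$, so $\|p\|\le\frac43\|p\|_I$. It follows that

$$\tfrac12|p(a)-p(-a)|\le3ma\|p\|\le4ma\|p\|_I .$$

By the Hahn–Banach and Riesz representation theorems, there is a signed measure $\tau$ on $I$ with $|\tau|(I)\le4ma$ such that $\int p\,d\tau=\frac12(p(a)-p(-a))$ for all these polynomials.

Define $\omega(dx)=(a/x)\,\tau(dx)$. Then $|\omega|(I)\le4ma\le\frac13$ and $\int|x|\,d|\omega|\le4ma^2$. Taking $p=x^{k-1}$ gives

$$\int x^k\,d\omega=\tfrac12\big(a^k+(-a)^k\big)\qquad\text{for }1\le k\le m .$$

Let $\omega=\omega_+-\omega_-$ be the Jordan decomposition. Obtain $\nu_0$ from $\frac12\omega_+$, and $\nu_1$ from $\frac14\langle a\rangle+\frac14\langle-a\rangle+\frac12\omega_-$, by placing the missing probability at zero. Their moments agree up to order $m$. Moreover $e_0\le2ma^2\le a/6$ and $e_1\ge a/2$. ∎

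The assumption $\kappa\ge324$ implies $\alpha<1$ and $\beta\ge\kappa\gamma^2\ge2\gamma^2$. Set

$$m=\lfloor\kappa/324\rfloor,\qquad a=\frac{9\gamma}{1-\alpha}.$$

Then $ma\le\beta/(36\alpha)\le1/36$, so Lemma 6.1 applies. It gives

$$(1-\alpha)e_0\le18\gamma\,ma\le\beta/2,\qquad(1-\alpha)(e_1-e_0)\ge3\gamma .$$

Since $\beta/2\le\beta-\gamma^2\le\alpha$, there is $x_*\in[0,1]$ with $(1-\alpha)e_0+\alpha x_*=\beta-\gamma^2$. For $b\in\{0,1\}$ define

$$\mu_b=(1-\alpha)\nu_b+\alpha\langle x_*\rangle .$$

These laws satisfy

$$\int|x|\,d\mu_0=\beta-\gamma^2,\qquad\int|x|\,d\mu_1\ge\beta-\gamma^2+3\gamma\ge\alpha+\gamma^2 . \tag{7}$$

### 6.2 The hard instances

For $b\in\{0,1\}$, draw a function $f:[K^2]\to[K]\times\{\pm1\}$, written $f(x)=(J(x),\sigma(x))$, as follows.

1. Draw biases $\theta_1,\dots,\theta_K$ independently from $\mu_b$.
2. Independently for each $x$, draw a uniform *label* $J(x)\in[K]$ and then a *sign* $\sigma(x)$ with mean $\theta_{J(x)}$.

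We write $\mathbb E_b$ for expectation over this choice. On a uniform input $x$, the sampler $P_f$ outputs $(J(x),\sigma(x))$ and the sampler $Q_f$ outputs $(J(x),-\sigma(x))$. Evaluating either sampler amounts to one query to $f$.

We have $\mathrm{TV}(P_f,Q_f)=\sum_j|V_j|$, where $V_j=K^{-2}\sum_{x:J(x)=j}\sigma(x)$. Given the biases, $V_j$ has mean $\theta_j/K$ and variance at most $K^{-3}$. Also, $K^{-1}\sum_j|\theta_j|$ has variance at most $1/K$. Therefore

$$\mathbb E_b\Big|\mathrm{TV}(P_f,Q_f)-\int|x|\,d\mu_b\Big|\le\frac2{\sqrt K}\le\frac{\gamma^2}{100}.$$

By (7) and Markov's inequality,

$$\Pr\nolimits_1[\mathrm{TV}(P_f,Q_f)\ge\alpha]\ge0.99,\qquad\Pr\nolimits_0[\mathrm{TV}(P_f,Q_f)\le\beta]\ge0.99 . \tag{8}$$

### 6.3 Entropies of small samplers

For a randomized algorithm $A$ that queries $f$, let $A^f$ denote its output distribution with $f$ held fixed.

**Lemma 6.2.** If $A$ makes at most $q$ queries and outputs $R$ bits, then

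$$\big|\mathbb E_1H(A^f)-\mathbb E_0H(A^f)\big|\ \le\ 0.1+2(R+6)\Big(q\,2^{-m}+\frac{q^2}K\Big).$$

*Proof.* For a distribution $p=(p_z)$ and $t>0$, define $U_t(p)=\sum_z(1-e^{-tp_z})$. The first three steps prove that

$$\big|\mathbb E_1U_t(A^f)-\mathbb E_0U_t(A^f)\big|\le2t\Big(q\,2^{-m}+\frac{q^2}K\Big). \tag{9}$$

*Step 1: removing collisions.* We may assume that $A$ never repeats a query. Let $\tilde A$ run $A$, but halt with output $\bot$ as soon as a query returns a label seen earlier.

For any values of the biases, the label returned by a new query is uniform and independent of the previous answers. So the probability of halting early, averaged over $f$, is at most $q^2/(2K)$. Since $|U_t(p)-U_t(p')|\le t\|p-p'\|_1$, replacing $A$ by $\tilde A$ changes each expectation in (9) by at most $tq^2/K$.

*Step 2: dependence on one bias.* Fix $j\in[K]$. Condition on all labels, on all biases other than $\theta_j$, and on all signs outside the set $\Omega=J^{-1}(j)$.

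Classify the random tapes of $\tilde A$ by the first point of $\Omega$ that they query, if there is one. This classification does not depend on the signs in $\Omega$. On a tape whose first such point is $x$, the output depends on those signs only through $\sigma(x)$, because a second query in $\Omega$ produces $\bot$. Consequently

$$\tilde A^f(z)=y_z+\sum_{x\in\Omega}w_{x,z}(\sigma(x))$$

for fixed nonnegative numbers $y_z$ and $w_{x,z}(\pm1)$. For either sign, $\sum_zw_{x,z}(\pm1)$ is the probability $\pi_x$ that $x$ is the first point queried in $\Omega$. Put $\Pi=\sum_{x\in\Omega}\pi_x$.

Given $\theta_j=\xi$, the signs in $\Omega$ are independent with mean $\xi$. The conditional expectation of $U_t(\tilde A^f)$ is therefore the polynomial

$$\Gamma(\xi)=\sum_z\Big(1-e^{-ty_z}\prod_{x\in\Omega}g_{x,z}(\xi)\Big),$$

where

$$g_{x,z}(\xi)=\frac{e^{-tw_{x,z}(1)}+e^{-tw_{x,z}(-1)}}2+\xi\,\frac{e^{-tw_{x,z}(1)}-e^{-tw_{x,z}(-1)}}2 .$$

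Now let $\xi$ be complex with $|\xi|\le1$. By the triangle inequality, $|g_{x,z}(\xi)|$ is at most the larger of the two exponentials, and so at most $1$. Also $|g_{x,z}'|\le\frac t2(w_{x,z}(1)+w_{x,z}(-1))$. The product rule gives

$$|\Gamma'(\xi)|\le\sum_z\sum_{x\in\Omega}|g'_{x,z}|\le t\,\Pi .$$

By Cauchy's estimate, every nonconstant coefficient of $\Gamma$ has absolute value at most $t\Pi$.

The signed measure $\mu_1-\mu_0=(1-\alpha)(\nu_1-\nu_0)$ is supported on $[-\frac12,\frac12]$, has total variation norm at most $2$, and annihilates polynomials of degree at most $m$. Hence

$$\Big|\int\Gamma\,d\mu_1-\int\Gamma\,d\mu_0\Big|\le2t\,\Pi\sum_{k>m}2^{-k}=2t\,\Pi\,2^{-m}. \tag{10}$$

*Step 3: changing all biases.* Change the laws of $\theta_1,\dots,\theta_K$ from $\mu_0$ to $\mu_1$ one at a time. At the $j$-th change, the data conditioned on in Step 2 have the same law before and after, and they are independent of $\theta_j$.

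The expectation of $\Pi$ is the probability that some query returns the label $j$, which is at most $q/K$. Averaging (10) and summing over $j$ bounds the total change by $2tq2^{-m}$. Together with Step 1, this proves (9).

*Step 4: entropy.* Integration by parts and Frullani's formula give, for $0\le x\le1$,

$$-x\ln x=\int_0^\infty\big(1-e^{-tx}-x(1-e^{-t})\big)\frac{dt}{t^2}.$$

Summing over the outputs, we get

$$H(p)=\int_0^\infty\frac{U_t(p)-(1-e^{-t})}{t^2}\,dt .$$

For a distribution on $R$-bit strings, $1-e^{-t}\le U_t(p)\le\min\{t,2^R\}$. So the integrand lies between $0$ and $\min\{\frac12,\,2^R/t^2\}$. The ranges $t\le0.1$ and $t\ge20\cdot2^R$ together contribute a number in $[0,0.1]$. On the remaining range we apply (9) and use $\int dt/t=\ln(200\cdot2^R)\le R+6$. ∎

### 6.4 The cost of a polarizer

Let $(A,B)$ have cost $S$, and suppose that it polarizes with error $0.1$ on every pair $(P_f,Q_f)$ that satisfies the promise. Consider the Jensen–Shannon divergence

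$$\mathrm{JS}(f)=H\Big(\frac{A^f+B^f}2\Big)-\frac12H(A^f)-\frac12H(B^f).$$

It satisfies the standard bounds

$$\tfrac12\mathrm{TV}(A^f,B^f)^2\le\mathrm{JS}(f)\le\mathrm{TV}(A^f,B^f)\ln2 .$$

By (8), $\mathbb E_1\mathrm{JS}\ge0.99\cdot0.405>0.4$ and $\mathbb E_0\mathrm{JS}\le0.11\ln2<0.1$. So for at least one of the three samplers $A$, $B$ and $(A+B)/2$, the two expected entropies differ by at least $0.15$.

Each of these samplers makes at most $S$ queries and outputs at most $S$ bits. Lemma 6.2 gives

$$\frac1{40}\le(S+6)\Big(S\,2^{-m}+\frac{S^2}K\Big)\le\frac{2(S+6)^3}{\min\{2^m,K\}},$$

which is (4). ∎

## 7 Proofs

### 7.1 Proof of Theorem 2.1

The function $\Phi(x)=\|\Delta-xM\|_1$ is convex. For $|x|\ge1$ the matrix $\Delta-xM$ is semidefinite with trace $-x$, so $\Phi(x)=|x|$. Thus $\Phi''/2$, taken in the sense of distributions, is a probability measure on $[-1,1]$. Let $\theta$ have this law.

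The function $\Phi(x)-\mathbb E|\theta-x|$ has second derivative zero, so it is affine. It equals $\mathbb E\theta$ for $x\ge1$ and $-\mathbb E\theta$ for $x\le-1$. Hence it vanishes identically and $\mathbb E\theta=0$.

By homogeneity, $\|aM+b\Delta\|_1=\mathbb E|a+b\theta|$ for all real $a,b$. Also $\operatorname{tr}(aM+b\Delta)=a=\mathbb E(a+b\theta)$. Averaging these two identities gives (2). Finally, $\mathrm{TV}(P,Q)=\|\Delta\|_1=\mathbb E|\theta|$. ∎

### 7.2 Proof of Corollary 2.3

Let $y=1+u\theta$. By (2), $\delta_\lambda(M_u,M)=\mathbb E(y-\lambda)_+$ and $\delta_\lambda(M,M_u)=\mathbb E(1-\lambda y)_+$. Theorem 2.2 and Tonelli's theorem give

$$D(M_u\|M)=\mathbb E\int_1^\infty\Big(\frac{(y-\lambda)_+}\lambda+\frac{(1-\lambda y)_+}{\lambda^2}\Big)d\lambda=\mathbb E\,[\,y\ln y-y+1\,].$$

The Taylor series of the right-hand side is $\sum_{k\ge2}(-u)^k\,\mathbb E\theta^k/(k(k-1))$. Now $H(M_u)=-\operatorname{tr}M_u\ln M-D(M_u\|M)$, with the logarithm taken on the support of $M$. The first term is affine in $u$. ∎

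### 7.3 Proof of Theorem 4.1

For part 1, Theorem 3.3 with $k=2$ is a polynomial-time reduction to $\mathrm{SD}^{2/3,1/3}\in\mathrm{SZK}$ [SV03], or to $\mathrm{QSD}^{2/3,1/3}\in\mathrm{QSZK}$ [Wat02]. The classical reduction and proof system relativize.

For constant thresholds, membership follows by choosing rationals $\beta\le\beta'<\alpha'\le\alpha$. Hardness follows from Theorem 3.1 and the completeness of the two problems just named.

For part 2 we use the completeness theorem of [SV03], whose proof relativizes (see also [BCH+17]). It states the following. If a promise problem has an honest-verifier statistical zero-knowledge proof relative to $O$, then there are probabilistic polynomial-time oracle machines $A,B$ whose output distributions, with oracle $O$, are at distance at least $0.9$ on yes instances and at most $0.1$ on no instances.

Enumerate all pairs of polynomially clocked oracle machines. We defeat each pair in turn, fixing finitely many bits of $O$ at each stage. Let the polynomial $S(n)$ bound the running time and padded output length of the current pair, and put $K=2^{\lfloor n^{1/3}\rfloor}$. Since $\kappa(n)/\log n$ is unbounded and $1/\gamma(n)$ is polynomially bounded, there are arbitrarily large $n$ for which the hypotheses of Theorem 3.4 hold and $S(n)$ violates (4).

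Take such an $n$. Store the $i$-th bit of $f(x)$ at the oracle address $(x,i)$, choosing $n$ large enough that none of these addresses has been fixed. The samplers $P_f$ and $Q_f$ are then oracle circuits whose descriptions do not depend on $f$ and have length $O(n^{2/3}\log n)$. Pad this instance to length $n$. Set to zero every other unfixed oracle bit whose address has length at most $S(n)$.

On this instance, $A$ and $B$ are algorithms that query $f$ at cost at most $S(n)$. By Section 6.4, there is an $f$ for which $(P_f,Q_f)$ satisfies the promise and $(A,B)$ fails to polarize it. Write this $f$ into the oracle. Later stages do not change any bit that this instance or these executions can read. In the limit every pair of machines fails, so $\mathrm{SD}^{\alpha,\beta}$ has no statistical zero-knowledge proof relative to $O$. ∎
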